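# A stable birational Torelli theorem for hypersurfaces of degree at least five

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a very general complex hypersurface of degree $d\ge5$ and any dimension $n\ge3$. We prove that $X$ has no integral cohomological decomposition of the diagonal, and that the Hodge structure $H^n(X,\mathbb Q)_{\rm prim}$ occurs in every smooth projective variety stably birational to $X$. Hence only countably many smooth hypersurfaces of degree $d$ are stably birational to $X$. Whenever the generic Torelli theorem holds, for instance when $d\nmid n+2$, the only one is $X$ itself. The proof specializes correspondences to characteristic 2.

## 1. Introduction

When are two smooth Fano hypersurfaces birational, or stably birational? The best previous results are as follows.

* A smooth hypersurface of dimension $n\geq 3$ and degree $n+1$ is not birational to any other smooth hypersurface. Much less is known in lower degree [Kol18, §9].
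* After work of Kollár, Totaro, Schreieder and others [Kol95, Tot, Sch1], Hotchkiss [Hot] proved that a very general hypersurface of degree $d\ge5$ has no *Chow* decomposition of the diagonal, so is stably irrational. Böhning, von Bothmer, Pirutka and Zhang [BBPZ] extended this to $d=4$.
* By Shinder's theorem [Shi], two independently very general hypersurfaces in this range are then not stably birational. This still allows stable birational classes of large dimension in moduli. Voisin asked how large they can be [Sch2, Question 6.2].
* Voisin [Voi26] proved that a very general cubic or quartic *threefold* is determined, within its family, by its stable birational type. Her argument needs the absence of a *cohomological* decomposition of the diagonal, which is strictly stronger than the absence of a Chow decomposition [Ott]. She points out that this has not been established for Fano hypersurfaces of dimension at least 4. Her results there are conditional on it, and from dimension 5 on they need further hypotheses.

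We prove the missing statement for every degree $d\geq5$ and every dimension.

**Theorem A.** Let $X\subset\mathbb P^{n+1}_{\mathbb C}$ be a very general hypersurface of degree $d\ge5$, with $n\ge3$. Let $\Gamma$ be an integral $n$-cycle supported on $(D\times X)\cup(X\times D)$, for some closed subset $D\subsetneq X$. Then $\Gamma$ acts on $H^n(X,\mathbb Q)_{\rm prim}$ as multiplication by an even integer. In particular, $X$ has no integral cohomological decomposition of the diagonal.

**Theorem B.** Let $X$ be as above, and let $X'$ be a smooth projective variety stably birational to $X$.

1. The Hodge structure $H^n(X,\mathbb Q)_{\rm prim}$ embeds in $H^n(X',\mathbb Q)$, and $\dim X'\ge n$.
2. If $X'$ is a hypersurface of degree at most $d$, then it has degree $d$ and dimension $n$, and $H^n(X',\mathbb Q)_{\rm prim}\cong H^n(X,\mathbb Q)_{\rm prim}$. There are only countably many such $X'$ up to isomorphism.
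3. In (2), $X'\cong X$ whenever the generic Torelli theorem with rational coefficients holds for $(n,d)$. This includes all cases with $d\nmid n+2$, and all cases with $d$ sufficiently large.

Quartics are not covered by our method.

**Method and credit.** Chen and Stapleton [CS], building on [Kol95], obtain congruences for the degree of a rational self-map of $X$. They specialize its graph along Mori's degeneration [Mor] and then to characteristic $p$, where inseparability forces divisibility by $p$. We apply this idea to a different integer: the scalar by which an arbitrary correspondence acts on primitive cohomology.

Mori's degeneration turns one equation into a new variable. We do this for about $n/2$ quadrics at once, and obtain a quadric bundle over a base that has holomorphic top forms. In characteristic 2 its even Clifford algebra specializes to a purely inseparable field. This forces congruences linking the action on middle cohomology to the action on holomorphic forms.

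Degenerations to quadric bundles are central in [Sch1, Hot]. Passing to lower-dimensional strata comes from [NO], and Lemma 3 is in the spirit of [Sai]. Constraining cycles on quadrics by Swan's computation of their $K$-theory [Swa] is an idea of Karpenko [Kar]. The passage from Theorem A to Theorem B follows [Voi26].

## 2. Multipliers and their specialization

Outside §5, varieties are complex. Cohomology has rational coefficients unless indicated.

### 2.1. Vanishing cohomology

For a smooth hyperplane section $i:Y\hookrightarrow P$ of a smooth projective variety, put
$$V(Y)=\ker\big(i_*:H^{\dim Y}(Y)\to H^{\dim Y+2}(P)\big).$$
The monodromy on $V(Y)$ is absolutely irreducible. It is either finite or Zariski dense in the orthogonal or symplectic group [Del, §4.4]. In the finite case the Hodge decomposition is monodromy invariant, so $V(Y)$ consists of Hodge classes. For very general $Y$, Hodge tensors are fixed by a subgroup of finite index. This gives two standard facts for very general $Y$.

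**(M1)** If $V(Y)$ does not consist of Hodge classes, it is a simple Hodge structure with endomorphism ring $\mathbb Q$.

**(M2)** If $T$ is a simple polarizable Hodge structure of dimension greater than 1, fixed before choosing $Y$, then $\operatorname{Hom}(T,V(Y))=0$.

### 2.2. Multipliers

Let $Y$ be smooth and projective, and let $V\subset H^{\dim Y}(Y)$ be a subspace. Define $I(Y,V)\subset\mathbb Z$ to be the group of integers $m$ with the following property. There is an integral cycle $\Gamma$ of dimension $\dim Y$, supported on $Y\times D$ for some closed $D\subsetneq Y$, such that
$$\int_\Gamma a\times b=m\int_Y ab\qquad\text{for all }a,b\in V.$$
For a hypersurface write $I(X)=I(X,H^n(X)_{\rm prim})$.

The data $(\Gamma,D)$ are parametrized by countably many proper relative Hilbert schemes, and the displayed condition is locally constant in families. So the smooth hypersurfaces with $m\in I(X)$ form a countable union of closed sets. Consequently:

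**(∗)** Either $I(X)\subset2\mathbb Z$ for very general $X$, or some odd $m$ lies in $I(X)$ for every smooth $X$ of that degree and dimension.

In the next two lemmas, $\mathcal X$ is a flat projective family over a smooth curve with local parameter $t$. For $t\neq0$, the fibre $X_t$ is a smooth hypersurface of dimension $n$ with $m\in I(X_t)$. The hyperplane class $H$ is assumed to extend to $\mathcal X$. By the same countability argument, after a finite base change the cycles $\Gamma_t$ and divisors $D_t$ can be chosen in algebraic families.

**Lemma 1 (passing to a component).** Suppose $X_0=W\cup W'$ is reduced, with smooth components $W,W'$. Let $V\subset H^n(W)$ consist of classes that vanish on $W\cap W'$ and, if $n$ is even, are orthogonal to $H^{n/2}$. Then $m\in I(W,V)$.

*Proof.* By Mayer–Vietoris, classes $a,b\in V$ extend to classes on $X_0$ that vanish on $W'$. These extend to a neighbourhood of $X_0$ and restrict to primitive classes $a_t,b_t$ on $X_t$, with $\int_{X_t}a_tb_t=\int_Wab$.

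Let $\Gamma_0$ be the limit cycle. Discard its components contained in $W'\times X_0$ or $X_0\times W'$. What remains is a cycle $\Gamma_W$ on $W\times(W\cap D_0)$, where $\dim D_0\le n-1$. It satisfies
$$\int_{\Gamma_W}a\times b=\int_{\Gamma_t}a_t\times b_t=m\int_Wab.\qquad\square$$

**Corollary 2.** If $I(X)\subset 2\mathbb Z$ for very general quintics of dimension $n$, the same holds in every degree $d\ge5$.

*Proof.* Degenerate to the union of a very general quintic $W$ and a general hypersurface $W'$ of degree $d-5$. Primitive classes of $W$ vanish on $W\cap W'$, by the Lefschetz theorem. Apply (∗) and Lemma 1. $\square$

**Lemma 3 (passing to the double locus).** Suppose $\mathcal X$ is smooth and $X_0=W\cup W'$ is reduced, with smooth components meeting transversally along a connected variety $Y$. Suppose $H^n(W)\to H^n(Y)$ is surjective. Let $V\subset H^{n-1}(Y)$ be killed by the Gysin maps to both $W$ and $W'$. Then $m\in I(Y,V)$.

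*Proof.* We use the standard topological model of the degeneration [Cle]. Near $Y$ there are normal coordinates $u,v$, with values in dual Hermitian line bundles, such that $t=uv$. For small $t>0$, the fibres $X_t$ are identified with a fixed space $M$, obtained by gluing the real oriented blow-ups of $W$ and $W'$ along $Y$. As $t\to0$, the maps $M\cong X_t\subset\mathcal X$ converge uniformly to a collapsing map $\kappa:M\to X_0$. This map is a homeomorphism away from $Y$, and is a circle bundle $p:S\to Y$ over $Y$.

Let $j:S\hookrightarrow M$ be the inclusion. For $\eta\in H^n(M)$ and $b\in H^{n-1}(Y)$, put $\operatorname{res}\eta=p_*j^*\eta$ and $\tilde b=j_*p^*b$. Then
$$\int_M\eta\,\tilde b=\pm\int_Y(\operatorname{res}\eta)\,b.\tag{1}$$
Here and below the signs depend only on $n$. For even $n$ we have $\operatorname{res}H^{n/2}=0$, so $\tilde b$ is always primitive.

*Step 1: every $a\in V$ is the residue of a primitive class.* The Gysin sequences give classes on $W\setminus Y$ and $W'\setminus Y$ whose restrictions to $S$ both push forward to $a$. Their difference on $S$ comes from $H^n(Y)$, so it can be removed using a class on $W$. The two classes then glue to a class $\eta$ on $M$. If $n$ is even, subtract a multiple of $H^{n/2}$ to make $\eta$ primitive.

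*Step 2: a support estimate.* Fix an irrational $\theta\in(0,1)$, and put $S_t=\{|u|=t^\theta\}\subset X_t$. It is isotopic to $S$, compatibly with the projections to $Y$.

Normalize the total space of a component of the family $\Gamma_t$. Outside a subset of dimension at most $n-1$ of its special fibre, both $t$ and the pullback of a local equation of $W$ from the second factor are units times powers of a single coordinate. At such a point $\log|u|/\log|t|$ has a rational limit, which differs from $\theta$. Hence all limit points of $|\Gamma_t|\cap(X_t\times S_t)$ lie in an algebraic set $C\subset X_0\times Y$ of dimension at most $n-1$.

The same argument applied to $D_t\cap S_t$ lets us assume that $C\subset X_0\times D_Y$, with $\dim D_Y\le n-2$.

*Step 3: the cycle.* Intersect $[\Gamma_t]$ with $X_t\times S_t$ and project to $M\times Y$. This gives a class $\gamma\in H_{2n-1}(M\times Y,\mathbb Z)$ independent of $t$. By Step 2, $\gamma$ is supported in every neighbourhood of the compact semialgebraic set $\tilde C=(\kappa\times1)^{-1}(C)$. So it comes from $H_{2n-1}(\tilde C,\mathbb Z)$.

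This group is generated by the circle bundles over those $(n-1)$-dimensional components of $C$ that lie in $Y\times Y$. Thus there is an integral $(n-1)$-cycle $\Gamma_Y$ on $Y\times D_Y$ such that
$$\int_{\Gamma_t}\eta\times\tilde b=\pm\int_{\Gamma_Y}\operatorname{res}\eta\times b .$$
Together with (1) and Step 1, this gives $\pm m\in I(Y,V)$. $\square$

## 3. From quintics to quadric bundles

Let $N=n+1\ge5$. Put
$$r=\lceil (N+1)/2\rceil,\qquad k=N-r,\qquad s=\lceil r/2\rceil .$$
Then $k\geq2$, and $N$ equals $2k+1$ or $2k+2$. There are four possibilities.

| $N$ | $r$ | $k$ | Case |
|---|---|---|---|
| $4s-1$ | $2s$ | $2s-1$ | I |
| $4s-2$ | $2s$ | $2s-2$ | II |
| $4s-3$ | $2s-1$ | $2s-2$ | II |
| $4s-4$ | $2s-1$ | $2s-3$ | III (here $s\ge3$) |

Let $Z=\{Q_1=\dots=Q_r=0\}\subset\mathbb P^N$ be a very general intersection of quadrics. Let $\mathcal P$ be the blow-up of $\mathbb P^N\times\mathbb A^1$ along $Z\times0$. Its exceptional divisor $P$ is a $\mathbb P^r$-bundle over $Z$, with fibre coordinates
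$$(w_0:w_1:\dots:w_r)=(t:Q_1:\dots:Q_r).$$
The fibre of $\mathcal P$ over $0$ is $P\cup\mathrm{Bl}_Z\mathbb P^N$. The two components meet along $P_\infty=\{w_0=0\}\cong Z\times\mathbb P^{r-1}$.

Put $h=2H-P$. This class is generated by the sections $Q_j$ and $tx_ix_j$. Consider the section of $2h+H$ given by
$$q=\sum_{0\le i\le j\le r}a_{ij}(x)\,w_iw_j,$$
where $\deg a_{00}=5$, $\deg a_{0j}=3$, and $\deg a_{ij}=1$ for $i,j\geq1$. These sections embed each fibre of $\mathcal P\to\mathbb A^1$. Take $q$ very general, and let $\mathcal X=\{q=0\}\subset\mathcal P$.

For $t\ne0$, the fibre $X_t$ is the quintic $q(t,Q_1,\dots,Q_r)=0$. By Bertini, the family is semistable near $t=0$. Its special fibre is $W\cup W'$, where $W$, $W'$ and $W_\infty=W\cap W'$ are smooth hyperplane sections of $P$, $\mathrm{Bl}_Z\mathbb P^N$ and $P_\infty$ respectively. Define
$$(Y,\Pi)=\begin{cases}(W,P)& r\text{ odd},\\ (W_\infty,P_\infty)& r\text{ even}.\end{cases}$$
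In both cases $\pi:\Pi\to Z$ is a $\mathbb P^{2s-1}$-bundle, and $Y\in|2h+H|$ is a quadric bundle of relative dimension $e=2s-2$.

**Lemma 4.** If $m\in I(X)$ for all smooth quintics $X\subset\mathbb P^N$, then $m\in I(Y,V(Y))$.

*Proof.* Suppose $r$ is odd. The Gysin map $H^n(W_\infty)\to H^{n+2}(P_\infty)$ is injective by Lefschetz. So $V(W)$ restricts to zero on $W_\infty$, and Lemma 1 applies.

Suppose $r$ is even. By Lefschetz, $H^{n-1}(W)$ and $H^{n-1}(W')$ come from the ambient varieties. Their restrictions to $W_\infty$ are therefore orthogonal to $V(W_\infty)$, so both Gysin maps kill $V(W_\infty)$. The composite $H^n(P)\to H^n(P_\infty)\to H^n(W_\infty)$ is surjective, by the projective bundle formula and hard Lefschetz. So Lemma 3 applies. $\square$

It remains to prove the following.

**Theorem 5.** $I(Y,V(Y))\subset2\mathbb Z$.

## 4. Congruences on the quadric bundle

Put $T=H^k(Z)_{\rm prim}$, so that $H\cdot T=0$. Since $2r\ge N+1$, the variety $Z$ has a nonzero holomorphic $k$-form $\omega$. By (M1), $T$ is simple with endomorphism ring $\mathbb Q$. So for each $\xi\in K_0(Z\times Z)_{\mathbb Q}$, the correspondence $\mathrm{ch}_k(\xi)$ acts on $T$ by a rational scalar $\tau(\xi)$. Transposition does not change this scalar.

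Let $\Gamma=\sum n_i\Gamma_i$ be any integral cycle of dimension $k+e$ on $Y\times Y$. For $a+b=e$, define $c_{a,b}\in\mathbb Q$ by
$$\int_\Gamma \alpha h^a\times\beta h^b=c_{a,b}\int_Z\alpha\beta\qquad(\alpha,\beta\in T).$$

In $K_0(\Pi\times\Pi)$, put $\gamma=\sum n_i[\mathcal O_{\Gamma_i}]$. Let $u_1,u_2$ be the two pullbacks of the nilpotent class $u=1-[\mathcal O(-h)]$. For $f\in\mathbb Q[[u_1,u_2]]$, set
$$\varphi(f)=\tau\big((\pi\times\pi)_*(\gamma f)\big).$$
The class $\gamma u_1^au_2^b$ is supported in dimension $k+e-a-b$, with associated cycle $\Gamma\cdot(h^a\times h^b)$. Hence
$$\varphi(u_1^au_2^b)=\begin{cases}c_{a,b}&a+b=e,\\0&a+b>e.\end{cases}\tag{2}$$

**Proposition 6.** For $f\in\mathbb Z[u_1,u_2]$ and $i=1,2$,
$$\varphi\Big(\frac f{2-u_i}\Big)\in\mathbb Z_{(2)}.$$

This is proved in §5. We first deduce Theorem 5 from it.

*Proof of Theorem 5.* Let $\Gamma$, supported on $Y\times D$, exhibit $m\in I(Y,V(Y))$. Put $\nu=e/2$.

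*Step 1: $c_{0,e}=0$.* The class $\bar\omega h^e$ has Hodge type $(e,\dim Y)$. It vanishes on the resolution of every proper subvariety of $Y$. Thus $\int_\Gamma\omega\times\bar\omega h^e=0$, whereas $\int_Z\omega\bar\omega\ne0$.

*Step 2: $c_{\nu,\nu}\in4\mathbb Z_{(2)}$.* For $f=u_1^au_2^b$ with $a+b=e-1$, we have
$$\frac f{2-u_1}-\frac f{2-u_2}=\frac{f\,(u_1-u_2)}{(2-u_1)(2-u_2)}.$$
By (2), applying $\varphi$ to the right side gives $(c_{a+1,b}-c_{a,b+1})/4$. By Proposition 6 this lies in $\mathbb Z_{(2)}$. So all the $c_{a,b}$ are congruent modulo 4, and Step 1 gives the claim.

*Step 3: $c_{\nu,\nu}\equiv2m \pmod 4$.* Let $\alpha\in T$ be integral, and let $i:Y\hookrightarrow\Pi$ be the inclusion. By the integral Lefschetz theorem, there is $y_\alpha\in H^{k+e}(Y,\mathbb Z)$ with $i_*y_\alpha=\alpha h^{\nu+1}$. Also
$$i_*(\alpha h^\nu)=\alpha h^\nu(2h+H)=2\alpha h^{\nu+1}.$$
Therefore $2y_\alpha-\alpha h^\nu\in V(Y)$.

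Consider the integral bilinear form $B(x,y)=\int_{\Gamma-m\Delta}x\times y$. It vanishes on $V(Y)\times V(Y)$ by assumption. It vanishes on $V(Y)\times Th^\nu$ and on $Th^\nu\times V(Y)$ by (M2). So for integral $\alpha,\beta\in T$,
$$(c_{\nu,\nu}-2m)\int_Z\alpha\beta=B(\alpha h^\nu,\beta h^\nu)=4B(y_\alpha,y_\beta)\in4\mathbb Z .$$

The integral classes in $T$ form a primitive sublattice, of rank at least 2 and corank at most 1, in the unimodular lattice $H^k(Z,\mathbb Z)$. Such a sublattice cannot be totally isotropic modulo 2. We may therefore choose $\alpha,\beta$ with $\int_Z\alpha\beta$ odd. This proves the claim.

Steps 2 and 3 show that $m$ is even. $\square$

## 5. Specialization to characteristic 2

Let $\mathbb F=\overline{\mathbb F}_2$, and use affine coordinates with $x_0=1$. Put $g=\lfloor k/2\rfloor$ and
$$G=\sum_{i=1}^g x_{2i-1}x_{2i},\qquad y=\begin{cases}0&k\text{ even},\\x_k&k\text{ odd}.\end{cases}$$
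Fix an odd prime $\ell$, and a prime above 2 of the ring of algebraic integers in $\overline{\mathbb Q}_\ell$. "Unit" will mean a unit at that prime.

### 5.1. The special base

**Lemma 7.** There is a smooth complete intersection $Z_0\subset\mathbb P^N_{\mathbb F}$ of $r$ quadrics such that:

1. $x_1,\dots,x_k$ is a separating transcendence basis of $L=\mathbb F(Z_0)$;
2. if $N$ is even, then $x_{k+1}=G+y^2$ in $L$;
3. the Frobenius of a finite field of definition has a unit eigenvalue on $H^k(Z_0,\overline{\mathbb Q}_\ell)$.

*Proof.* If $N$ is odd, let all the quadrics vary. If $N$ is even, take $Q_1=x_0x_{k+1}+\lambda(G+y^2)$, and let $\lambda$ and the other $k+1$ quadrics vary. In both cases the parameter space is irreducible.

The general member is smooth by Bertini. For $N$ even, this uses that $\{Q_1=0\}$ is a cone over a smooth quadric, whose vertex $\mathbb P^k$ is missed by $k+1$ general quadrics.

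Taking the freely varying quadrics to be $x_0x_j$, for the remaining indices $j>k$, gives a point where the projection to $(x_1,\dots,x_k)$ is étale. So (1) holds for the general member.

Since $2r-2\le N$, the Koszul complex identifies $H^k(Z_0,\mathcal O)$ with $H^N(\mathbb P^N,\mathcal O(-2r))$. Under this identification, Frobenius acts by $\eta\mapsto Q_1\cdots Q_r\,\eta^2$. Choose the $Q_j$ to be monomials in disjoint sets of variables, using every variable. For $N$ even, this means $\lambda=0$ and one $Q_j$ is a square. Then $(Q_1\cdots Q_r)^{-1}$ is a nonzero fixed class. So Frobenius on $H^k(Z_0,\mathcal O)$ is not nilpotent for the general member.

By Katz's congruence formula [Kat], the zeta function modulo 2 is the alternating product of the factors $\det(1-t\,\mathrm{Fr}\mid H^i(Z_0,\mathcal O))$. This gives (3). Rescaling $x_{k+1}$ gives (2). $\square$

### 5.2. Inseparability forces divisibility

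Let correspondences act from the second factor to the first.

**Lemma 8.** Let $\xi\in K_0(Z_0\times Z_0)_{\mathbb Q}$, and suppose $\mathrm{ch}_k(\xi)$ acts on $H^k(Z_0,\mathbb Q_\ell)_{\rm prim}$ by a rational scalar $\tau$. Let $L_1/L$ be purely inseparable of degree $2^a$. Suppose the restriction of $\xi$ to $\operatorname{Spec}L\times Z_0$ is the push-forward of an integral class on $\operatorname{Spec}L_1\times Z_0$. Then $\tau\in2^a\mathbb Z_{(2)}$.

*Proof.* First let $\xi'$ be any integral class in $K_0(Z_0\times Z_0)$. We claim that the eigenvalues of
$$\Phi_{\xi'}(x)=\mathrm{pr}_{1*}\big(\mathrm{ch}(\xi')\cdot \mathrm{pr}_2^*(x\cdot\mathrm{td}\,Z_0)\big)$$
on $H^*(Z_0,\mathbb Q_\ell)$ are algebraic integers.

By Riemann–Roch, the powers of this operator have the same form, and its supertrace is the integer $\chi(\xi'|_\Delta)$. If $k$ is even, there is no odd cohomology. If $k$ is odd, the operator preserves the full lattice $\mathrm{ch}\,K_0(Z_0)$ in even cohomology. In either case all its powers have integral trace. This implies the claim [Kle, Lemma 2.8].

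Now let $\mathrm{Fr}:Z_0\to Z_0$ be the Frobenius of a finite field of definition. Take the field large enough that the extension of function fields defined by $\mathrm{Fr}$ contains $L_1$.

The ring $L_1\otimes_LL_1$ is local of length $2^a$, with residue field $L_1$. So pushing forward from $L_1$ to $L$ and pulling back again is multiplication by $2^a$ on $K_0$. By the localization sequence,
$$(\mathrm{Fr}\times1)^*\xi=2^a\xi'+\xi'',$$
where $\xi'$ is integral and $\xi''$ is a rational class supported on $D\times Z_0$, for some divisor $D$.

The action of $\mathrm{ch}_k(\xi'')$ on $H^k$ factors through $H^{k-2}(\tilde D)(-1)$, where $\tilde D\to D$ is a smooth projective alteration. Choose a larger finite field over which all these data are defined. Let $E$ be the generalized eigenspace of its Frobenius on $H^k$ for a unit eigenvalue. This eigenvalue has weight $k>0$, so it is not a power of 2.

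All cohomology outside the primitive part is spanned by powers of $H$. Hence $E$ is primitive, it is preserved by $\mathrm{ch}_k(\xi')$, and it is killed by $\mathrm{ch}_j(\xi')$ for $j\ne k$. The Todd class acts on $E$ as the identity, since $H\cdot E=0$. Also $\mathrm{ch}_k(\xi'')$ kills $E$, because no Frobenius eigenvalue on $H^{k-2}(\tilde D)(-1)$ is a unit. Therefore
$$\Phi_{\xi'}|_E=2^{-a}\,\tau\,\mathrm{Fr}^*|_E .$$
The eigenvalues on the left are algebraic integers, and those of $\mathrm{Fr}^*|_E$ are units. So $2^{-a}\tau\in\mathbb Z_{(2)}$. $\square$

### 5.3. A Clifford algebra with purely inseparable reduction

Write $[a,b]_\lambda$ for the binary form $aw^2+\lambda ww'+bw'^2$. Over $L(\epsilon)$ consider the nondegenerate form
$$q_\epsilon=[a_0,b_0]_{\lambda_0}\perp\dots\perp[a_{s-1},b_{s-1}]_{\lambda_{s-1}},$$
with the following blocks. The cases refer to the table in §3.

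* Block $0$ is $[1,x_k]_{\epsilon^7}$ in Case I, and $[1,G+y^2]_{\epsilon^7}$ in Cases II and III.
* For $1\le i\le g$, block $i$ is $[x_{2i-1},x_{2i}]_{\epsilon^4}$.
* In Cases I and II we have $g=s-1$. In Case III we have $g=s-2$, and the last block is $[x_k,x_1x_k]_{\epsilon^2}$.

On the chart $x_0=1$, this form is a specialization of the equation of $Y$. Indeed, by Lemma 7(2), when $r$ is even all its coefficients have degree at most 1 on $Z_0$. When $r$ is odd, one diagonal coefficient is quadratic, and we take it as the coefficient of $w_0^2$.

Let $C_0$ be the even Clifford algebra of $q_\epsilon$. It has dimension $2^{2s-1}$.

**Lemma 9.** There is an $L[\epsilon]$-subalgebra $\Lambda\subset C_0$, free of rank $2^{2s-1}$, such that $L_1=\Lambda/\epsilon\Lambda$ is a purely inseparable field extension of $L$.

*Proof.* The Clifford algebra has generators $e_i,f_i$ with $e_i^2=a_i$, $f_i^2=b_i$ and $[e_i,f_i]=\lambda_i$. Generators from different blocks commute, since the characteristic is 2. For $i\ge1$, put $E_i=e_0e_i$ and $F_i=e_0f_i$. These satisfy the same relations as $e_i,f_i$. Put
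$$\zeta=\epsilon^7\sum_{i\geq 0}e_if_i/\lambda_i.$$
We have
$$[e_if_i,e_i]=\lambda_ie_i,\qquad [e_if_i,f_i]=\lambda_if_i,\qquad (e_if_i)^2=a_ib_i+\lambda_ie_if_i.$$
It follows that $\zeta$ is central in $C_0$, and that
$$\zeta^2=b_0+\epsilon^7\zeta+\epsilon^6c\qquad\text{for some }c\in L[\epsilon].$$
The elements $E_i,F_i,\zeta$ generate $C_0$.

In Cases II and III, put
$$\sigma=\sum_{i=1}^gE_iF_i,\qquad\rho=(\zeta+\sigma+y)/\epsilon^2.$$
Then $\sigma^2=G+\epsilon^4\sigma$. Consequently
$$\rho^2=\sigma+\epsilon^2c+\epsilon^3(\sigma+y+\epsilon^2\rho),$$
and $[\rho,E_i]=\epsilon^2E_i$, $[\rho,F_i]=\epsilon^2F_i$ for $i\le g$.

In Case III, also put $\delta=(F_{s-1}+E_1E_{s-1})/\epsilon$. Then
$$\delta^2=E_1,\qquad[\delta,E_{s-1}]=\epsilon,\qquad[\delta,F_1]=\epsilon^3E_{s-1},\qquad[\delta,\rho]=\epsilon E_1E_{s-1}.$$

Let $\Lambda$ be generated by $E_i,F_i$ for $1\le i\le g$, together with:

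* $\zeta$, in Case I;
* $\rho$, in Case II;
* $E_{s-1},\rho,\delta$, in Case III.

In each case there are $2s-1$ generators, and all commutators between them not listed above vanish.

Give $\zeta,\rho,\delta$ weight 2, and the other generators weight 1. The relations express each square and each commutator in terms of smaller weight. So the $2^{2s-1}$ ordered squarefree monomials span $\Lambda$. They also span $C_0$ over $L(\epsilon)$, so they form a basis.

All commutators vanish modulo $\epsilon$. In the three cases, the remaining relations present $\Lambda/\epsilon\Lambda$ as
$$L^{1/2},\qquad L^{1/2}(G^{1/4}),\qquad L^{1/2}(G^{1/4},x_1^{1/4}).$$
At each step we adjoin the square root of a nonsquare, because $x_1,\dots,x_k$ is a 2-basis of $L$ and $dG\wedge dx_1\ne0$. So these are fields, of degrees $2^k$, $2^{k+1}$ and $2^{k+2}$ respectively. In each case the degree equals $2^{2s-1}$. $\square$

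### 5.4. Proof of Proposition 6

By transposition we may take $i=1$. Put
$$\xi=2^{2s-1}(\pi\times\pi)_*\Big(\frac{\gamma f}{2-u_1}\Big)\in K_0(Z\times Z)_{\mathbb Q}.$$
We must show that $\tau(\xi)\in2^{2s-1}\mathbb Z_{(2)}$.

*Specializing the class.* The coefficients of the $Q_j$ and of $q$ are algebraically independent over $\mathbb Q$. Send them to the coefficients of the equations of $Z_0$ and of $q_\epsilon$. This extends to a place of $\mathbb C$ with values in $\overline{\mathbb F(\epsilon)}$.

The varieties $Z$ and $\Pi$ have smooth reduction at this place. Taking flat limits of the $\Gamma_i$, the same formula defines the reduction $\xi_\Omega$ of $\xi$, over some finite extension $\Omega$ of $\mathbb F(\epsilon)$. The limits lie scheme-theoretically in $\{q_\epsilon=0\}\times\Pi$.

Choose a discrete valuation ring $R\subset\Omega$ above $\epsilon=0$, and specialize once more to $\xi_0\in K_0(Z_0\times Z_0)_{\mathbb Q}$. By smooth proper base change, $\mathrm{ch}_k(\xi_0)$ still acts on primitive cohomology by $\tau(\xi)$.

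*The generic point of the first factor.* Let $A$ be the local ring of $Z_0\times\operatorname{Spec}R$ at the generic point of the special fibre. It is a discrete valuation ring, with residue field $L$ and fraction field $\mathcal L=\Omega(Z_0)$. Let $\mathsf Q$ be the smooth quadric $q_\epsilon=0$ over $\mathcal L$. Extend the Clifford algebra $C_0\oplus C_1$ to $\mathcal L$.

On $\mathsf Q$, left multiplication by the tautological vector $w$ gives a complex
$$\cdots\to C_0\otimes\mathcal O(-2)\to C_1\otimes\mathcal O(-1)\to C_0\otimes\mathcal O\to C_1\otimes\mathcal O(1)\to\cdots.$$
It is locally split exact, because locally there is a vector $v$ with $vw+wv=1$. The cokernel $\mathcal U$ of $C_1\otimes\mathcal O(-1)\to C_0\otimes\mathcal O$ is therefore a vector bundle. It carries a right $C_0$-action.

Right multiplication by $e_0$ exchanges $C_0$ and $C_1$. This gives an exact sequence of vector bundles
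$$0\to\mathcal U(-1)\to C_0\otimes\mathcal O\to\mathcal U\to0.$$
Thus $(2-u)[\mathcal U]=2^{2s-1}$ in $K_0(\mathsf Q)$.

It follows that the restriction of $\xi_\Omega$ to $\operatorname{Spec}\mathcal L\times Z_0$ is the push-forward of $\gamma f\cdot[\mathcal U]$, where $\gamma f$ is viewed as an integral class on $\mathsf Q\times\Pi$. So this restriction is an integral combination of classes of coherent sheaves with a $C_0$-action.

*Reduction.* Extend each of these sheaves to an $A$-flat coherent sheaf on $\operatorname{Spec}A\times Z_0$. Replace the extension by the submodule it generates under $\Lambda\otimes_{L[\epsilon]}A$. This submodule is again coherent and $A$-flat, and its special fibre is a module over $\Lambda/\epsilon\Lambda=L_1$.

Specialization in $K_0$ is independent of the choice of flat extension, and it commutes with restriction to the generic point. So the restriction of $\xi_0$ to $\operatorname{Spec}L\times Z_0$ is the push-forward of an integral class over $L_1$. Lemmas 8 and 9 give $\tau(\xi)\in2^{2s-1}\mathbb Z_{(2)}$. $\square$

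## 6. Proofs of the main theorems

*Proof of Theorem A.* A quintic threefold has a nonzero holomorphic 3-form, so $I(X)=0$ in that case. For quintics with $n\ge4$, statement (∗), Lemma 4 and Theorem 5 give $I(X)\subset2\mathbb Z$. Corollary 2 extends this to all $d\ge5$.

By (M1), every integral $n$-cycle on $X\times X$ acts on $H^n(X)_{\rm prim}$ by an integer, and its transpose acts by the same integer. For a cycle supported on $X\times D$ or on $D\times X$, this integer lies in $I(X)$, so it is even.

A cohomological decomposition $[\Delta]=[X\times x]+[\Gamma]$, with $\Gamma$ supported on $D\times X$, would make the identity act by an even integer. So none exists. $\square$

*Proof of Theorem B.* (1) Consider the correspondences in $\mathrm{CH}_{\dim U}(U\times U')$, for smooth projective varieties $U,U'$. Those supported over a proper closed subset of $U$ form an ideal under composition. Indeed, they are exactly the correspondences that act as zero on $\mathrm{CH}_0$ over every field extension.

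Modulo this ideal, birational maps and the projections $U\times\mathbb P^a\to U$ are invertible. So there are $A\in \mathrm{CH}_n(X\times X')$ and $B\in \mathrm{CH}_{\dim X'}(X'\times X)$ such that
$$B\circ A=\Delta_X+\Gamma,\qquad\Gamma\text{ supported on }D\times X.$$
By Theorem A, $A^*B^*$ acts on $H^n(X)_{\rm prim}$ by an odd integer. Hence $B^*$ embeds this Hodge structure in $H^n(X')$.

If $\dim X'<n$, then $B$ is supported over a proper closed subset of $X$, and so is $B\circ A$. It would then act by an even integer, a contradiction.

(2) A smooth hypersurface of dimension other than $n$ has $b_n\le1$, so $\dim X'=n$. The primitive Betti number increases strictly with the degree. Hence $X'$ has degree $d$, and the embedding in (1) is an isomorphism of primitive Hodge structures.

By Griffiths' infinitesimal Torelli theorem, the moduli space is covered by countably many local deformation spaces on which the period map is injective. There are only countably many rational markings. So only countably many $X'$ have this Hodge structure.

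(3) The generic Torelli theorem with rational coefficients says that, for very general $X$, the isomorphism of Hodge structures in (2) forces $X'\cong X$. For $d\ge5$ and $d\nmid n+2$, it is due to Donagi [Don] and Cox–Green [CG]; see [Voi22, Theorem 0.2 and the discussion following it] for this formulation. For $d\mid n+2$ and $d$ sufficiently large, it is [Voi22, Theorem 0.5]. $\square$
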